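# Arnold's planetary tori are doubly exponentially stable for any number of planets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the spatial planetary problem with any number of planets and almost all masses, we prove that most nearly circular, nearly coplanar motions lie on invariant tori that are doubly exponentially stable. The main step is to verify a steepness condition for the planetary Birkhoff normal form. We do this by showing that the poles created by mean-motion resonances force steepness.

## 1. Introduction

A star of mass 1 and $N\ge2$ planets of masses $\mu m_i$ are described, in heliocentric coordinates on $\mathbb R^{6N}$, by

$$H_\mu=\sum_i\Big(\frac{|\mathbf y_i|^2}{2m_i}-\frac{m_i}{|\mathbf x_i|}\Big)+\mu f,\qquad f=\frac12\Big|\sum_i\mathbf y_i\Big|^2-\sum_{i<j}\frac{m_im_j}{|\mathbf x_i-\mathbf x_j|}.$$

Let $a_i$ be the semi-major axes, $\Lambda_i=m_i\sqrt{a_i}$, and $C$ the length of the total angular momentum. For a compact box $A\subset\{0<a_1<\dots<a_N\}$ put

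$$\mathcal D(A,\epsilon)=\Big\{a\in A,\ \sum\Lambda_i-C<\epsilon^2\Big\}.$$

In this region eccentricities and mutual inclinations are $O(\epsilon)$.

An invariant torus is *doubly exponentially stable with exponent $\sigma$* if there are $K,c,r_0>0$ such that every solution starting within distance $r\le r_0$ of it stays within distance $Kr$ for $|t|\le\exp\exp(cr^{-\sigma})$.

### Known results

Arnold's theorem provides a positive measure set of invariant tori [A, R, F, CP1]. Diophantine tori are stable for singly exponential times [PW]. The semi-major axes are stable for times exponential in a power of $1/\mu$ [Ne, Ni]. For general $N$, the individual secular actions are stable for polynomial times away from resonances [CP2]. There are also computer-assisted estimates for truncated models [GLS].

Morbidelli and Giorgilli [MG] proved double exponential stability of a torus under a convexity assumption, which fails in the planetary problem [Pi]. Bounemoura, Fayad and Niederman [BFN] replaced convexity by steepness of a Birkhoff polynomial, and showed that this holds after adding a generic polynomial to the Hamiltonian. That argument says nothing about a given system such as $H_\mu$.

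Pinzari [Pi] verified steepness for the planar three-body problem, and raised the question of how to check it for general $N$. The planetary problem also motivates the explicit criteria of [Ba]. To my knowledge, neither steepness nor double exponential stability has been proved for the spatial problem, even for $N=2$.

### The new result

**Theorem.** *Let $N\ge2$. For almost every $m\in(0,\infty)^N$ the following holds. Fix $A$, $\eta>0$ and $0<\sigma<1/(3N-1)$. For every sufficiently small $\epsilon$ there is $\mu_0>0$ such that, for all $0<\mu<\mu_0$, all but a fraction $\eta$ of the volume of $\mathcal D(A,\epsilon)$ lies on analytic quasi-periodic invariant tori of dimension $3N-1$ that are doubly exponentially stable in $\mathbb R^{6N}$ with exponent $\sigma$.*

*Moreover, once the direction of the angular momentum is fixed, each of these tori is a Diophantine Lagrangian torus with a stably steep Birkhoff polynomial for $\psi(H_\mu)+\chi(C)$, for suitable polynomials $\psi,\chi$.*

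The polynomials $\psi,\chi$ only rescale time and add a rigid rotation. The result is not effective. We do not bound the degree of the steep polynomial, and $K,c,r_0$ depend on $\mu$ and on the torus. Steepness is proved for the full normal form, not for its truncation at first order in $\mu$.

### Method

We use the key idea of [BFN]: double exponential stability holds whenever a finite jet of the normal form avoids a certain algebraic set. We cannot perturb the Hamiltonian to move the jet off this set. We move it instead by derivations of the field generated by its coefficients. These derivations exist because the normal form has poles on a dense set of resonances.

The use of such poles goes back to Poincaré's non-integrability theorem; see also [G]. Adding a function of the angular momentum is a device of Herman and Féjoz [F].

## 2. Steepness from derivations

Throughout, constant and linear terms are omitted from jets and Birkhoff polynomials when steepness is discussed.

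A real polynomial $p_0$ on $\mathbb R^d$ of degree at most $s$ is *stably steep* if there are $c,\delta>0$ such that

$$\max_{0\le\rho\le\xi}\ \min_{x\in V,\,|x|=\rho}|\nabla(p|_V)(x)|>c\,\xi^{s-1}\qquad(0<\xi\le\delta)$$

for all proper subspaces $V\ne0$ and all polynomials $p$ of degree at most $s$ near $p_0$.

**Theorem [BFN, Theorem A].** *An analytic Lagrangian invariant torus with $\tau$-Diophantine frequency and a stably steep Birkhoff polynomial of some order $s$ is doubly exponentially stable with exponent $1/(1+\tau)$.*

It is stated there for $s=[d^2/2+2]$. That value matters only for genericity, and the proof (Theorem 2.1, Proposition 3.2 and Theorem A.1 there) applies verbatim to every $s\ge2$.

Let $\mathbb K$ be algebraically closed of characteristic zero, and let $g\in\mathbb K[[x_1,\dots,x_d]]$ have order at least 2. For a subspace $V$, the Milnor number of $g|_V$ is the codimension of its Jacobian ideal $\mathrm{Jac}$. By Nakayama's lemma, it exceeds $M$ exactly when $\mathrm{Jac}+\mathfrak m^{M+1}$ has codimension greater than $M$. This is a Zariski closed condition on $V$ and the $(M+1)$-jet of $g$.

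Let $\mathcal Z_M$ be the set of $(M+1)$-jets for which this happens for some $V\neq0$. Grassmannians are complete, so $\mathcal Z_M$ is Zariski closed and defined over $\mathbb Q$.

The next lemma is a version of Ilyashenko's criterion [I].

**Lemma 1.** *If $g$ is real and its $(M+1)$-jet is not in $\mathcal Z_M$, then its Taylor polynomial of order $2M+1$ is stably steep.*

*Proof.* Let $\pi=(p,V)$ vary near $(p_0,V_0)$, where $p_0$ is that Taylor polynomial and $V_0$ is real. Write $p|_V$ as $g_\pi(x)$ in an orthonormal frame depending analytically on $V$.

The germ $(x,\pi)\mapsto(\nabla g_\pi(x),\pi)$ is finite, of multiplicity at most $M$. By the preparation theorem and Cayley–Hamilton, $|x|^2$ satisfies a monic equation of degree $M$ with coefficients analytic in $(\nabla g_\pi(x),\pi)$. Hence there are monic polynomials $Q_\pi$ of degree $M$ with

$$|Q_\pi(|x|^2)|\le K|\nabla g_\pi(x)|$$

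for small $x$, uniformly in $\pi$. Chebyshev's bound gives $\max_{[0,\xi^2]}|Q_\pi|\ge(\xi^2/4)^M$. Compactness of the real Grassmannians finishes the proof. ∎

Derivations of $\mathbb K$ act on power series coefficientwise. Call $\xi\in\mathbb K^d$ *free for $g$* if, for each $r\ge2$, some derivation $\mathsf D_r$ of $\mathbb K$ satisfies

$$\mathsf D_rg=(\xi\cdot x)^r+O(x^{r+1}).$$

**Lemma 2.** *If the free vectors span $\mathbb K^d$, then $g''(0)$ is invertible and, for some $M$, the $(M+1)$-jet of $g$ is not in $\mathcal Z_M$.*

*Proof.* Suppose $g|_V$ has infinite Milnor number. Then there is a formal curve $\gamma(t)=vt^e+\cdots$ in $V$, with $v\ne0$ and $e\ge1$, along which $\nabla(g|_V)=0$. In particular $g(\gamma)=0$.

Let $\xi$ be free. A basis of $V$ has at most $d^2$ coordinates, so some nontrivial $\mathbb K$-linear combination $\mathsf D$ of $\mathsf D_2,\dots,\mathsf D_{d^2+2}$ kills them all. Then $\mathsf D\gamma$ takes values in $V$, and

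$$0=\mathsf D\big(g(\gamma)\big)=(\mathsf Dg)(\gamma)+\nabla g(\gamma)\cdot\mathsf D\gamma=(\mathsf Dg)(\gamma).$$

The lowest term of $\mathsf Dg$ is a nonzero multiple of some $(\xi\cdot x)^r$, so $\xi\cdot v=0$. Since the free vectors span, $v=0$, a contradiction.

The closed sets $\{V:\text{the Milnor number of }g|_V\text{ exceeds }M\}$ therefore decrease to the empty set. By Noetherianity one of them is empty.

Finally, if $g''(0)v=0$, applying $\mathsf D_2$ to $v^Tg''(0)v=0$ gives $\xi\cdot v=0$ for every free $\xi$. So $v=0$. ∎

## 3. The planetary Hamiltonian

### Coordinates

Let $G_i$ and $\Theta_i$ be the length and the vertical component of the angular momentum of planet $i$. Let $\lambda_i,\varpi_i,\theta_i$ be its mean longitude and its longitudes of perihelion and node. The Poincaré variables are $\Lambda,\lambda$ and

$$z_i=\sqrt{\Lambda_i-G_i}\,e^{-\mathrm i\varpi_i},\qquad\zeta_i=\sqrt{G_i-\Theta_i}\,e^{-\mathrm i\theta_i}.$$

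The Kepler part is $h=-\sum m_i^3/(2\Lambda_i^2)$. Its gradient is $n=(a_i^{-3/2})_i$ and its Hessian is negative definite.

Put $Z_i=z_i/\sqrt{\Lambda_i}$ and $Y_i=\zeta_i/\sqrt{\Lambda_i}$. The $\lambda$-average $\bar f$ of $f$ is even in $(Z,Y)$, with the Laplace–Lagrange quadratic part

$$\sum_{i<j}m_im_j\Big(-c_{ij}(|Z_i|^2+|Z_j|^2)+2c'_{ij}\operatorname{Re}Z_i\bar Z_j+c_{ij}|Y_i-Y_j|^2\Big).$$

Here $c_{ij}=\alpha b^{(1)}_{3/2}(\alpha)/(4a_j)$ and $c'_{ij}=\alpha b^{(2)}_{3/2}(\alpha)/(4a_j)$ with $\alpha=a_i/a_j$, extended symmetrically in $i,j$. The Laplace coefficients $b_s^{(k)}$ are power series in $\alpha$ with nonnegative coefficients, and $0<c'_{ij}<c_{ij}$. For these classical facts see [MD, Chapters 6–7].

The secular frequencies are the eigenvalues of

$$(A^hZ)_i=a_i^{-1/2}\sum_{j\ne i}m_j(c'_{ij}Z_j-c_{ij}Z_i),\qquad(A^vY)_i=a_i^{-1/2}\sum_{j\ne i}m_jc_{ij}(Y_i-Y_j).$$

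Discard the zero eigenvalue of $A^v$, whose eigenvector is constant. There remain $N$ *horizontal* and $N-1$ *vertical* modes $b$, with frequencies $\Omega_b$. The traces give Herman's relation $\sum_b\Omega_b=0$. Normalize the real eigenvectors $v^b=(Z^b,Y^b)$ by $\sum_i\Lambda_i\big((Z^b_i)^2+(Y_i^b)^2\big)=1$.

Let $\mathcal V$ be the invariant manifold on which the total angular momentum points vertically upwards. It has dimension $2d$, where $d=3N-1$.

**Lemma 3.** *Near parameters $(a,m)$ at which $A^h$ and $A^v$ have simple spectra, $\mathcal V$ has analytic symplectic coordinates $(\Lambda,\lambda,w)$ with $w\in\mathbb C^{2N-1}$ small. With $J_b=|w_b|^2$,*

$$C=\sum\Lambda_i-\sum J_b,\qquad\bar f=f_0(\Lambda)+\Omega\cdot J+O(w^4).$$

*The quartic part of $\bar f$, and the restriction of the complexified $f$ to $\bar w=0$, are obtained from their Poincaré expressions by substituting $(Z,Y)=\sum w_bv^b$.*

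*Proof.* Pass to the eigenbasis, and let $w_0$ be the discarded component. This change is symplectic after a shift of $\lambda$ that is bilinear in the new variables and their conjugates.

The equation of $\mathcal V$ is $\sum\zeta_i(2\Lambda_i-2|z_i|^2-|\zeta_i|^2)^{1/2}=0$. It gives $w_0=O(w^3)$, independent of $\lambda$. The symplectic form on $\mathcal V$ is therefore the standard one plus $d\operatorname{Im}(\bar w_0\,dw_0)$.

Moser's path method removes the extra term by a map $\mathrm{id}+O(w^5)$ that commutes with translations of $\lambda$ and with $w\mapsto e^{\mathrm it}w$. Comparing the moment maps of these actions shows that $\Lambda$ is unchanged, and gives the formula for $C$. The correction to $\bar f$ is $O(w^6)$. By equivariance, every monomial of $w_0$, of $\bar w_0$ and of the $O(w^5)$ correction contains a factor $\bar w_b$. ∎

Apart from the diagonal form of $\bar f$, this construction works near every $(a,m)$.

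Write $I=(\Lambda,J)$ and $\mathbf c=\nabla C=(1,\dots,1,-1,\dots,-1)$. The monomial $e^{\mathrm ik\cdot\lambda}w^\alpha\bar w^\beta$ has *harmonic* $\nu=(k,l)$, where $l=\alpha-\beta$. By rotation invariance, only harmonics with

$$\sum k_i=\sum l_b\tag{1}$$

occur. In particular such a monomial has degree at least $|\sum k_i|$ in $(w,\bar w)$.

### Three non-vanishing statements

Let $T(J)$ be the quadratic form obtained by averaging the quartic part of $\bar f$ over the phases of $w$.

For $s\ge2$ put $\beta_s=a_s^{-1/2}c_{1s}$. Call $a$ *admissible* if $\beta_2,\dots,\beta_N$ are linearly independent over $\mathbb Q$. The number $a_1^{3/2}\beta_s$ is a positive, strictly increasing analytic function of $a_1/a_s$. So almost every $a$ is admissible, and the same is true on each hypersurface $a_1/a_j=\text{const}$.

We will use the primitive vectors

$$k=(p+q)\mathbf e_j-p\,\mathbf e_1,\qquad j\ge2,\quad p,q\ge2\text{ coprime},\quad q\text{ even}.\tag{2}$$

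Let $f_{k,b}$ be the coefficient of $e^{\mathrm ik\cdot\lambda}w_b^q$ in $f$.

**Lemma 4.**

1. *For admissible $a$ and almost every $m$, both spectra are simple, and $l\cdot\Omega\ne0$ for every integer vector $l\ne0$ with $\sum l_b=0$.*
2. *If $b$ is horizontal and $a$ is admissible, then $f_{k,b}\ne0$ for almost every $m$. If $b$ is vertical, then $f_{k,b}\neq0$ whenever $Y^b_1\ne Y^b_j$.*
3. *For almost every $(a,m)$, the form $T$ is nondegenerate on $\{\sum J_b=0\}$.*

*Proof.* Fix an admissible $a$, and continue eigenvalues and eigenvectors analytically in $m\in\mathbb C^N$. At $m=\mathbf e_1$, the spectra of $A^h$ and $A^v$ are $\{0,-\beta_s\}$ and $\{0,\beta_s\}$, so they are simple. The eigenvector for $\mp\beta_s$ is $\mathbf e_s$.

(1) Restrict to the plane $\{m_s=0\text{ for }s\ne1,j\}$. There all eigenvalues are linear in $m$, except the two horizontal ones issuing from $0$ and $-\beta_j$. Their discriminant is

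$$c_{1j}^2(x-y)^2+4c_{1j}'^2xy,\qquad x=m_ja_1^{-1/2},\quad y=m_1a_j^{-1/2}.$$

It is not a square, because $0<c'_{1j}<c_{1j}$. So a loop exchanges these two modes and fixes all others. These transpositions generate all permutations of the horizontal modes.

Suppose $l\cdot\Omega=0$ on an open set of masses, and continue this identity to a neighbourhood of $\mathbf e_1$. Applying the transpositions shows that the horizontal $l_b$ have a common value $l_*$. Subtract $l_*\sum\Omega_b=0$ and evaluate at $\mathbf e_1$. Admissibility shows that the vertical $l_b$ also equal $l_*$. Then $\sum l_b=0$ forces $l=0$.

(2) For horizontal $b$ we have $f_{k,b}=m_1m_j\,p_k(Z_1^b,Z_j^b)$, where $p_k$ is homogeneous of degree $q$ and independent of $m$. Every horizontal eigenline can be continued to the one that equals $\mathbb C\mathbf e_j$ at $m=\mathbf e_1$. So it suffices to show $p_k(0,1)\ne0$.

In this case planet 1 is circular. Since $p\ge2$, the kinetic part of $f$ does not contribute. Let $\mathsf e$ and $E$ be the eccentricity and eccentric anomaly of planet $j$, and put $\vartheta=\frac12\mathsf e\,e^{\mathrm iE}$. On $\bar z_j=0$, Kepler's equation becomes

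$$\vartheta e^{-\vartheta}=t:=Z_je^{\mathrm i\lambda_j}/\sqrt2,\qquad\text{so}\qquad\vartheta=\sum_{s\ge1}\frac{s^{s-1}}{s!}t^s.$$

The complex position of planet $j$ and its conjugate become $a_je^{\mathrm i\lambda_j}e^{\vartheta}$ and $a_je^{-\mathrm i\lambda_j}e^{-\vartheta}(1-\vartheta)^2$. With $\alpha=a_1/a_j$ and $\gamma_s=4^{-s}\binom{2s}s$, the coefficient of $e^{-\mathrm ip\lambda_1}$ in $1/|\mathbf x_1-\mathbf x_j|$ is

$$a_j^{-1}e^{\mathrm ip\lambda_j}\sum_{s\ge0}\gamma_s\gamma_{s+p}\,\alpha^{2s+p}\,e^{p\vartheta}(1-\vartheta)^{-2s-2p-1}.$$

The coefficient of $t^q$ in this sum is positive, as required.

For vertical $b$, take $z=\bar z=\bar\zeta=0$. Both orbits are circular, so again the kinetic part does not contribute, and

$$|\mathbf x_1-\mathbf x_j|^2=a_1^2+a_j^2-2a_1a_j\cos(\lambda_1-\lambda_j)-\tfrac12a_1a_j(Y_1-Y_j)^2e^{\mathrm i(\lambda_1+\lambda_j)}.$$

Thus $f_{k,b}$ is a nonzero multiple of $(Y_1^b-Y_j^b)^q\,b^{(p+q/2)}_{(q+1)/2}(\alpha)$.

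(3) The determinant in question is algebraic in $m$ and independent of the labelling of the modes. It suffices to show that it is nonzero at $m=(1,\delta,\dots,\delta)$ for small $\delta$.

As $\delta\to0$, we have $\sqrt\delta\,v^b\to0$ for the horizontal mode issuing from $0$. For the two modes issuing from $\mp\beta_s$, we have $\sqrt\delta\,v^b\to a_s^{-1/4}\mathbf e_s$. Hence

$$\delta^{-1}T(\delta J)\longrightarrow\sum_{s\ge2}T_s(J_s^h,J_s^v),$$

where $T_s$ is the corresponding form for a test particle outside the circular planet 1. The variables $J_s^h,J_s^v$ with $s\ge2$ are coordinates on $\{\sum J_b=0\}$.

As $a_1/a_s\to0$, the leading nonconstant term of the averaged potential is the quadrupole. It is a nonzero multiple of $G^{-3}-3\Theta^2G^{-5}$, where $G=1-|Z_s|^2$ and $\Theta=G-|Y_s|^2$. Its Hessian determinant at $G=\Theta=1$ is $(-78)(-6)-30^2\ne0$. By analyticity, $\det T_s\ne0$ for almost every $a_1/a_s$. ∎

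Until §6, fix a small compact box $U$ in the variables $(n,m)$ on which Lemma 3 applies. A vertical eigenvector is not constant. So, shrinking $U$, we can choose for each vertical $b$ an index $j(b)$ with $Y_1^b\ne Y^b_{j(b)}$ on $U$. Countably many such boxes cover almost all parameters.

Call $(j,b)$ *allowed* if $b$ is horizontal and $j\ge2$, or if $b$ is vertical and $j=j(b)$.

## 4. The formal normal form

### The coefficient ring

A *divisor series* is a finite sum of expressions

$$\frac1{(l^1\cdot\Omega)\cdots(l^t\cdot\Omega)}\sum_{k^1,\dots,k^r}\frac{g_{k^1\dots k^r}(n,m)}{(k^1\cdot n)\cdots(k^r\cdot n)}.\tag{3}$$

The $l^i$ are nonzero integer vectors with zero sum. The $k^i\in\mathbb Z^N\setminus0$ have coordinate sums bounded in absolute value by some $Q$, called the *level*. The numerators are holomorphic on a common complex neighbourhood of $U$, where they decay exponentially in $\sum|k^i|$.

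These series and their termwise derivatives converge wherever $n$ is Diophantine and the $l^i\cdot\Omega$ are nonzero. Put $\Sigma_\rho=U\cap\{n_1=\rho n_j\}$.

**Lemma 5.** *Let $s$ be a divisor series.*

1. *Either $s\ne0$ almost everywhere, or $s$ and all its termwise derivatives vanish almost everywhere.*
2. *Suppose that $\rho_0>1$ and that no divisor $k\cdot n$ occurring in $s$ vanishes identically on $\Sigma_{\rho_0}$. Then, for $\rho$ near $\rho_0$, $s$ converges almost everywhere on $\Sigma_\rho$. As a function of $(n_2,\dots,n_N,m)$, this restriction depends continuously on $\rho$ for local convergence in measure. In particular, if $s=0$ almost everywhere, then $s=0$ almost everywhere on $\Sigma_{\rho_0}$.*

*Proof.* By Lemma 4(1) we may clear the denominators $l\cdot\Omega$.

(1) Fix almost any values of all variables except $n_i$. Then $s$ is holomorphic for small $\operatorname{Im}n_i>0$. On nontangential approach to a real Diophantine point $n^*$, we have $|k\cdot n|\ge c|k\cdot n^*|$ for all $k$. So the nontangential limits of $s$ and its derivatives are the termwise sums.

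By the Lusin–Privalov theorem, a holomorphic function with zero nontangential limits on a set of positive measure vanishes identically. (Compare the use of boundary uniqueness in [MS].) So the dichotomy holds on almost every line in the $n_i$ direction. It holds in the $m_i$ directions by analyticity. The indicator function of $\{s=0\}$ is thus almost everywhere independent of each variable, hence constant.

(2) If $k$ is supported on $\{1,j\}$, then $k\cdot n=n_j\big(k_1(\rho-1)+k_1+k_j\big)$ on $\Sigma_\rho$. Since $|k_1+k_j|\le Q$, those divisors of this kind that occur in $s$ are uniformly bounded away from zero near $\rho_0$.

Every other divisor involves some $n_i$ with $i\ne1,j$, so $\int_{\Sigma_\rho}|k\cdot n|^{-1/2}$ is bounded uniformly in $k$ and $\rho$. By Hölder's inequality, the tails of (3) tend to zero in $L^{1/(2r)}(\Sigma_\rho)$, uniformly in $\rho$. Finite partial sums are clearly continuous in measure. ∎

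By part 1, divisor series modulo equality almost everywhere form an integral domain $\mathcal S$, on which the derivations $\partial/\partial\Lambda_i$ act.

### Normalization

Normalize $H_\mu$ formally, by Lie transforms with rotation-invariant generators, in two stages.

- **Averaging.** Remove the dependence on $\lambda$, order by order in $\mu$. This divides by the numbers $k\cdot n$.
- **Birkhoff normalization.** Remove the dependence on the phases of $w$, using generators independent of $\lambda$. This divides by the numbers $l\cdot\Omega$, where $\sum l_b=0$ by (1).

Each coefficient of the result arises from finitely many products, derivatives, averages and inversions of $n\cdot\partial_\lambda$ or $l\cdot\Omega$. These operations preserve the form (3), with numerators also analytic in $\lambda$, and (1) bounds the level. We obtain

$$B=h(\Lambda)+\mu\big(f_0+\Omega\cdot J+T(J)+O(J^3)\big)+O(\mu^2)\ \in\ \mathcal S[[\mu,J]].\tag{4}$$

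The series $B$ does not depend on the order in which terms are removed. To see this, give $w,\bar w$ degree 1 and $\mu$ degree 3. All generators have degree at least 3, so bracketing with them raises the degree. A transformation between two normal forms $B,B'$ factors, degree by degree, as $e^{\operatorname{ad}W}e^{\operatorname{ad}W_0}$, where $W_0$ depends only on $(I,\mu)$ and $W$ has zero average over all angles. If $\{W,B\}\ne0$, its lowest term is also the lowest term of $B'-B$. That term would be independent of the angles and have zero average, which is impossible. So $B'=B$.

## 5. Resonances force steepness

Let $\mathbb F$ be the fraction field of $\mathcal S[[\mu,J]]$. Gradients are taken with respect to $I$. Put $\omega=\nabla B$ and $j^rB=(\partial^\alpha B)_{|\alpha|\le r}$.

For an allowed pair $(j,b)$, let $\kappa_{jb}$ be the vector whose only nonzero components, in the positions $\Lambda_1,\Lambda_j,J_b$, are

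$$\big(-(\omega_j+\omega_b),\ \ \omega_1+\omega_b,\ \ \omega_1-\omega_j\big).$$

Here $\omega_j=\partial_{\Lambda_j}B$ and $\omega_b=\partial_{J_b}B$. This vector is orthogonal to $\omega$ and to $\mathbf c$.

The next proposition says that $\nabla^2B\,\kappa_{jb}$ is a characteristic direction of every algebraic differential equation satisfied by $B$.

**Proposition 6.** *Let $r\ge2$, and let $P$ be a polynomial over $\mathbb Q$ with $P(j^rB)=0$. Write $P_\alpha$ for its partial derivatives. For every allowed pair,*

$$\Gamma(B):=\sum_{|\alpha|=r}P_\alpha(j^rB)\,(\nabla^2B\,\kappa_{jb})^\alpha=0.$$

*Proof.* Take $k$ as in (2), with $q$ large, such that $\Sigma_\rho$ meets the interior of $U$ for $\rho=1+q/p$. Then $k\cdot n=-p(n_1-\rho n_j)$. Let $\mathcal S_k\subset\mathcal S$ be the subring of elements representable without divisors from $\mathbb Zk$. Write $O_J(s)$ for a series of order at least $s$ in $J$.

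**Step 1: the polar part of $B$.** Carry out both stages of the normalization, but keep the terms whose $\lambda$-harmonic is a nonzero multiple of $k$. This gives $B^\circ(I,\mu)+F$, with no divisors from $\mathbb Zk$. By (1), the part of $F$ with $\lambda$-harmonic $sk$ is $O(w^{|s|q})$.

Let $F_l$ be the part of $F$ with harmonic $\nu_l=(k,l)$, and set

$$g_l=|F_l|^2,\qquad D_l=\nu_l\cdot\nabla B^\circ.$$

Both belong to $\mathcal S_k[[\mu,J]]$, and $g_l=O_J(|l|_1)$ with $|l|_1\ge q$.

Now remove $F$, dividing its term of harmonic $\nu$ by $\mathrm i\,\nu\cdot\nabla B^\circ$, which is invertible in $\mathcal S[[\mu,J]]$. The terms quadratic in $F$ are $O(\mu^2w^{2q-2})$, and the higher ones are $O(w^{3q-4})$. Removing the angle-dependent quadratic terms changes the normal form by $O(w^{4q-6})$. Averaging the quadratic terms gives the usual second-order formula

$$B=B^\circ-\sum_{|l|_1\le2q}\phi_l+O_J(\tfrac32q-2),\qquad\phi_l=\nu_l\cdot\nabla\Big(\frac{g_l}{D_l}\Big)=O_J(q-1).\tag{5}$$

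Drop the index $l$ when $l=q\mathbf e_b$. Then

$$g=\big(\mu^2|f_{k,b}|^2+O(\mu^3)\big)J_b^q+O_J(q+1).\tag{6}$$

Indeed, the generators of order $\mu^0$ have degree at least 4 in $(w,\bar w)$, so they do not change the coefficient of $\mu e^{\mathrm ik\cdot\lambda}w_b^q$.

**Step 2: the pole of highest order.** Insert (5) into $P(j^rB)=0$. For large $q$ the terms quadratic in the $\phi_l$ fall into the remainder, so

$$P(j^rB^\circ)-\sum_l\sum_{|\alpha|\le r}P_\alpha(j^rB^\circ)\,\partial^\alpha\phi_l=O_J(\tfrac32q-2-r).$$

In the sum for $l=q\mathbf e_b$, the highest power of $1/D$ is $D^{-r-2}$. Its coefficient is

$$\pm(r+1)!\;g\,(\nu\cdot\nabla D)\sum_{|\alpha|=r}P_\alpha(j^rB^\circ)(\nabla^2B^\circ\nu)^\alpha.$$

Multiply the equation by $D^{r+2}\Pi$, where $\Pi$ is the product of $D_l^{r+2}$ over the other $l$ in (5).

If $\omega$ and $\kappa_{jb}$ are computed from $B^\circ$, then in the positions $\Lambda_1,\Lambda_j,J_b$ we have

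$$q\kappa_{jb}-(\omega_1-\omega_j)\nu=(-D,D,0).$$

So, after multiplying by $((\omega_1-\omega_j)/q)^r$, we may replace $\nabla^2B^\circ\nu$ by $\nabla^2B^\circ\kappa_{jb}$ modulo $D$. We obtain

$$\Pi\,g\,(\nu\cdot\nabla D)\,\Gamma(B^\circ)-DW=O_J(\tfrac32q-2-r),\qquad W\in\mathcal S_k[[\mu,J]].\tag{7}$$

**Step 3: restriction to the resonance.** The left side of (7) has coefficients in $\mathcal S_k$. Expand them in $t=n_1-\rho n_j$ at a point of $\Sigma_\rho$. By Lemma 5, at almost every such point (7) becomes a relation in $\mathbb C[[t,\mu,J]]$.

Since $D=-pt+O(\mu)$, the equation $D=0$ has a formal solution $t=t(\mu,J)=O(\mu)$. Substitute it into (7). By Lemma 4, at almost every point of $\Sigma_\rho$ the factors behave as follows.

- Each other $D_l$ becomes $D_l-D=\mu\big((l-q\mathbf e_b)\cdot\Omega+O(\mu,J)\big)$. So $\Pi$ has order $0$ in $J$.
- By (6), $g$ has order exactly $q$ in $J$.
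- The factor $\nu\cdot\nabla D=k^Th''k+O(\mu)$ has order $0$ in $J$.

Orders add, because $\mathbb C[[\mu]]$ is a domain. Therefore

$$\Gamma(B^\circ)\big|_{t=t(\mu,J)}=O_J(\tfrac12q-2-r).\tag{8}$$

**Step 4: density.** Suppose $\Gamma(B)\ne0$. Choose a monomial $\mu^eJ^\beta$ with nonzero coefficient $s\in\mathcal S$, minimal for divisibility among such monomials.

For large $q$ we have $s\in\mathcal S_k$, because its level is less than $q$. By (5), $\Gamma(B^\circ)$ and $\Gamma(B)$ agree through degree $|\beta|$ in $J$. By minimality, the coefficient of $\mu^eJ^\beta$ on the left of (8) is $s|_{\Sigma_\rho}$. So $s=0$ almost everywhere on $\Sigma_\rho$.

The ratios $\rho=1+q/p$ from (2), with $q$ above any given bound, are dense in $(1,\infty)$. By Lemma 5(2), $s$ vanishes almost everywhere on $\Sigma_\rho$ for every irrational $\rho$. Fubini's theorem gives $s=0$, a contradiction. ∎

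**Proposition 7.** *There are an integer $M$, polynomials $\psi,\chi\in\mathbb Q[t]$, and a polynomial $\mathcal P$ over $\mathbb Q$ on $(M+1)$-jets such that $\mathcal P$ vanishes on $\mathcal Z_M$, is divisible by the Hessian determinant, and satisfies*

$$\Delta:=\mathcal P\big(j^{M+1}(\psi(B)+\chi(C))\big)\ne0\quad\text{in }\mathcal S[[\mu,J]].$$

*Proof.* Let $E=\omega^\perp\cap\mathbf c^\perp\subset\mathbb F^d$.

*The vectors $\kappa_{jb}$ span $E$.* Suppose $y$ is orthogonal to all of them. On each allowed triple of positions $(\Lambda_1,\Lambda_j,J_b)$, $y$ is a combination of $\omega$ and $\mathbf c$. Any two of the three positions determine this combination, since the three components of $\kappa_{jb}$ are nonzero. The allowed triples cover all positions and are connected through shared pairs. So $y\in\operatorname{span}(\omega,\mathbf c)$.

*The form $\nabla^2B$ is nondegenerate on $E$.* Write tangent vectors as $(\sqrt\mu\,X,X')$, and divide the form by $\mu$ and the constraint $\omega$ by $\sqrt\mu$. By (4), at $\mu=0$ and $J=0$ we get the form $h''\oplus T''$ on $\{n\cdot X=0,\ \sum X'_b=0\}$. It is nondegenerate by definiteness of $h''$ and Lemma 4(3). So the bordered Hessian determinant is nonzero.

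It follows that $\omega$, $\mathbf c$ and the vectors $\nabla^2B\,\kappa_{jb}$ span $\mathbb F^d$.

Adjoin indeterminates $\psi_r,\chi_r$ for $r\ge1$ to $\mathbb F$, and let $\mathbb K$ be the algebraic closure of the resulting field. Put

$$\beta(x)=\sum_{|\alpha|\ge1}\partial^\alpha B\,\frac{x^\alpha}{\alpha!},\qquad g(x)=\sum_{r\ge1}\big(\psi_r\beta(x)^r+\chi_r(\mathbf c\cdot x)^r\big),$$

and omit the linear term of $g$. The derivations $\partial/\partial\psi_r$ and $\partial/\partial\chi_r$ show that $\omega$ and $\mathbf c$ are free for $g$.

Let $\xi=\nabla^2B\,\kappa_{jb}$ and $r\ge2$. Proposition 6 says exactly that the assignment

$$\partial^\alpha B\mapsto0\quad(|\alpha|<r),\qquad\partial^\alpha B\mapsto r!\,\xi^\alpha/\psi_1\quad(|\alpha|=r)$$

is compatible with all algebraic relations over $\mathbb Q$. It therefore defines a derivation $\mathbb Q(j^rB)\to\mathbb K$. In characteristic zero this extends to a derivation of $\mathbb K$ that kills the indeterminates. The extension sends $g$ to $(\xi\cdot x)^r+O(x^{r+1})$, so $\xi$ is free.

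Lemma 2 now gives $M$ and a polynomial $\mathcal P$ of the required kind that is nonzero at the jet of $g$. Its value there is a nonzero polynomial over $\mathbb F$ in the $\psi_r,\chi_r$ with $r\le M+1$.

For polynomials $\psi,\chi$ of degree at most $M+1$, the Taylor coefficients at $B$ and $C$ are invertible $\mathbb F$-linear functions of the ordinary coefficients. Rational points are Zariski dense, so some rational choice of $\psi,\chi$ gives $\Delta\ne0$. ∎

## 6. Proof of the Theorem

### A KAM lemma with jets

**Lemma 8.** *Fix $d'\ge2$, $\tau>d'-1$, a number of parameters $u$, and $\ell\in\mathbb N$. There is $L$ such that the following holds for small $\delta$. Let $K$ be a compact subset of the unit ball of $\mathbb R^{d'}$. Let $H_0(I,u)$ and $R(\theta,I,u)$ be real-analytic on the complex $\delta$-neighbourhood of $\mathbb T^{d'}\times K\times\{0\}$, with*

$$|H_0|\le\delta^{-1},\qquad|R|\le\delta^L,\qquad|\det\partial_I^2H_0(I,0)|\ge\delta\ \text{ on }K.$$

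*Then $\mathbb T^{d'}\times K$ is covered, up to measure $\delta^\ell$, by analytic Lagrangian $\tau$-Diophantine invariant tori of $(H_0+R)|_{u=0}$. For each of them there is $I_*\in K$ such that the Birkhoff series of $H_0+R$ at the torus, in the variables $(y,u)$, agrees with $H_0(I_*+y,u)$ through order $\ell$, up to errors $\delta^\ell$ in the coefficients.*

*Proof.* We use the classical KAM theorem [Pö, Theorems A and B], on small balls on which the frequency map is invertible, as in [BC]. Its constants depend polynomially on the data, so it gives the following for some $s=s(d',\tau)$.

If $\gamma\le\delta^s$ and $\delta^L\le\gamma^s$, then tori with $(\gamma,\tau)$-Diophantine frequencies cover all but measure $\gamma\delta^{-s}$. Each has a linearizing embedding $(\varphi(\theta),v(\theta))$ that is $\gamma^{-s}\delta^{L/2}$-close to some $(\theta,I_*)$ on $|\operatorname{Im}\theta|<\delta/2$.

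Take $\gamma=\delta^{\ell+s}$. Keeping only the tori that meet $\mathbb T^{d'}\times K$, we may take $I_*\in K$. The map

$$(\theta,y)\mapsto\big(\varphi(\theta),\ v(\theta)+D\varphi(\theta)^{-T}y\big)$$

is symplectic. It transforms $H_0+R$ into $H_0(I_*+y,u)+O(\delta^{L/2-s'})$, with $s'$ independent of $L$. At $u=0$ the result has the form $\mathrm{const}+\omega\cdot y+O(y^2)$.

Remove the dependence on $\theta$ through total degree $\ell$ in $(y,u)$. Each of these finitely many steps inverts $\omega\cdot\partial_\theta$ on part of the small error, and loses a power of $\delta$ independent of $L$. Now take $L$ large. ∎

Call $(\Lambda_0,m)$ *good* if it lies in the interior of one of our boxes $U$, the vector $n(\Lambda_0)$ is Diophantine, the conclusions of Lemma 4(1) and 4(3) hold there, and $\Delta$ has a nonzero coefficient there. By Lemma 5 and Proposition 7, almost every pair is good.

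Fix $m$ such that almost every $\Lambda_0$ is good. In Steps 1 and 2, fix a good $\Lambda_0$ and put $X=\Lambda-\Lambda_0$.

### Step 1: limiting tori

Call a torus $\mathcal T_0\subset\mathcal V$ a *seed* if there are a real formal series $B^*(x,\mu)$ and a constant $C_*$ with the following two properties.

**(a)** For every $L$ there is an analytic family $\Phi_\mu$ of symplectic embeddings of a neighbourhood of $\mathbb T^d\times\{0\}$, with $\Phi_0(\mathbb T^d\times\{0\})=\mathcal T_0$, such that

$$H_\mu\circ\Phi_\mu=B^*(x,\mu)+O\big((|x|+|\mu|)^{L}\big),\qquad C\circ\Phi_\mu=C_*+\mathbf c\cdot x.$$

**(b)** The series $\Delta^*(x,\mu)=\mathcal P\big(j_x^{M+1}(\psi(B^*)+\chi(C_*+\mathbf c\cdot x))\big)$ is nonzero.

**Claim.** *As $\epsilon\to0$, seeds fill all but a fraction $o(1)$ of $\{\Lambda=\Lambda_0,\ |w|=\epsilon\}$.*

Since $n(\Lambda_0)$ is Diophantine, the averaging stage can be performed with formal series in $(X,\mu)$ whose coefficients are analytic in $(\lambda,w)$ on a fixed domain. It gives $h+\mu F(w,X,\mu)$. The Birkhoff series of $F$ at $w=0$ is the Taylor expansion of $(B-h)/\mu$ at $\Lambda_0$. Truncating and normalizing to a high order $L'$ turns $F$ into

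$$F_{L'}(J,X,\mu)+O\big((|w|^2+|X|+|\mu|)^{L'}\big),$$

where $F_{L'}$ is a Taylor polynomial of that series.

Choose $e$ such that the coefficient $\Delta_e(J)$ of $\mu^e$ in $\Delta$ is nonzero at $\Lambda_0$. Let its lowest homogeneous part have degree $s$. Choose a compact subset $K$ of the open simplex $\{J_b>0,\ \sum J_b=1\}$, of nearly full measure, on which this part has no zeros.

In polar coordinates for $w$, the action $S=\sum J_b$ is conjugate to a cyclic angle. Treat $u=(X,\mu,S-\epsilon^2)$ as parameters, leaving $2N-2$ degrees of freedom. By Lemma 4(3), the Hessian determinant in the remaining actions is bounded away from zero. So Lemma 8 applies on $\epsilon^2K$ with $\delta=\epsilon^3$, for any prescribed $\ell$, provided $L'$ is large.

For large $\ell$, the resulting tori cover all but a fraction $o(1)$ of the region over $\epsilon^2K$. Restore the angles $\lambda$ and the cyclic angle, and undo the coordinate changes. This gives $d$-dimensional tori $\mathcal T_0$ in $\{\Lambda=\Lambda_0,\ |w|=\epsilon\}$.

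At each torus, continue the Birkhoff normalization of $F$ to all orders in $(y,u)$. Call the result $F^*$, and put $B^*=h+\mu F^*$. The generators used after averaging are independent of the restored angles, so they define symplectic maps that preserve $\Lambda$ and $S$. Truncating all generators, and returning by a linear change to actions $x$ corresponding to $(\Lambda,J)$, proves (a).

The coefficient of $\mu^e$ in $\Delta^*(0,\mu)$ is a fixed polynomial in $C_*$ and in the coefficients of $B^*$ of order at most $M+1+e$. For $\ell$ and $L'$ large, Lemma 8 shows that it equals the lowest part of $\Delta_e$, evaluated at a point of $\epsilon^2K$, plus $o(\epsilon^{2s})$. It is therefore nonzero. This proves (b) and the claim.

### Step 2: stable tori near a seed

**Claim.** *Let $z$ lie on a seed. As $\mu\to0$, tori with the properties stated in the Theorem fill all but a fraction $o(1)$ of the ball of radius $\mu$ about $z$ in $\mathcal V$.*

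Put $\tilde H=\psi(H_\mu)+\chi(C)$. By (b),

$$\Delta^*(\mu\hat x,\mu)=\mu^s\big(Q(\hat x)+O(\mu)\big)$$

for some $s$ and some nonzero polynomial $Q$.

In the coordinates $\Phi_\mu$, the ball lies in a set $\{|\theta-\theta_0|\le R_0\mu,\ |x|\le R_0\mu\}$ of comparable volume. Choose a compact $K\subset\{|\hat x|\le R_0\}$, of nearly full measure, on which $Q\ne0$.

On $\mu K$, the jet of the truncated normal form of $\tilde H$ satisfies $|\mathcal P|\ge c\mu^s$. Its Hessian determinant satisfies a bound of the same form, because it divides $\mathcal P$ and the jet is bounded.

Apply Lemma 8 without parameters, with $\delta=\mu^{s+2}$, $\tau=1/\sigma-1>d-1$ and $\ell>\max(M+1,2d)$. By (a), its smallness hypothesis holds with an order of normalization independent of $K$. We obtain Diophantine tori of $\tilde H$ that cover $\mathbb T^d\times\mu K$ up to measure $o(\mu^{2d})$, and whose Birkhoff series satisfy $\mathcal P\ne0$.

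By Lemma 1, each such torus $\mathcal T$ has a stably steep Birkhoff polynomial. By [BFN], it is doubly exponentially stable for $\tilde H$ in $\mathcal V$, with exponent $\sigma$.

It remains to return to $H_\mu$. The first integrals $H_\mu$ and $C$ are constant on $\mathcal T$. Since $\mathcal T$ is Lagrangian, their flows preserve it. They are linear on $\mathcal T$, because they commute with a minimal linear flow. Also $\psi'(H_\mu)\ne0$ on $\mathcal T$, since otherwise the flow of $\tilde H$ on $\mathcal T$ would be a rigid rotation about the vertical axis. Near $\mathcal T$ the flows therefore satisfy

$$\phi^t_{H_\mu}=\phi_C^{-t\chi'/\psi'}\circ\phi_{\tilde H}^{t/\psi'},$$

where $\psi'$ and $\chi'$ are constant along orbits. The flow of $C$ consists of isometries that preserve $\mathcal T$. Hence $\mathcal T$ is doubly exponentially stable for $H_\mu$ in $\mathcal V$.

Finally, a point of $\mathbb R^{6N}$ at distance $r$ from $\mathcal T$ is carried into $\mathcal V$ by a rotation of angle $O(r)$. Rotations commute with the flow. So $\mathcal T$ and all its rotated copies are doubly exponentially stable in $\mathbb R^{6N}$. This proves the claim.

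### Step 3: measure

Let $\mathcal K_\mu\subset\mathcal V$ be a measurable subset of the union of the stable tori, maximal up to null sets. Put $\mathcal D'=\mathcal D(A,\epsilon)\cap\mathcal V$. Balls are taken in the coordinates $(\Lambda,\lambda,z,\zeta_2,\dots,\zeta_N)$, in which Liouville measure has a smooth positive density.

Given a sequence $\mu_i\to0$, let $E$ be the measurable set of points of $\mathcal D'$ such that the proportion of $\mathcal K_{\mu_i}$ in the ball of radius $\mu_i$ about the point tends to 1. By Step 2, $E$ contains every point of $\mathcal D'$ that lies on a seed.

Let $\varrho_i$ be the normalized indicator function of the ball of radius $\mu_i$. By dominated convergence,

$$\int_{\mathcal K_{\mu_i}^c}\mathbf 1_E*\varrho_i=\int_E\mathbf 1_{\mathcal K_{\mu_i}^c}*\varrho_i\longrightarrow0.$$

Since $\mathbf 1_E*\varrho_i\to\mathbf 1_E$ in $L^1$, it follows that $|E\setminus\mathcal K_{\mu_i}|\to0$.

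Fix $\eta'>0$. By Step 1, each good $\Lambda_0$ has a threshold $\epsilon(\Lambda_0)>0$ below which seeds fill a fraction at least $1-\eta'$ of each set $\{\Lambda=\Lambda_0,\ |w|=\text{const}\}$. Outer measure is continuous along increasing unions. So, for small $\epsilon$, the $\Lambda_0$ with $\epsilon(\Lambda_0)>\epsilon$ have relative outer measure at least $1-\eta'$. Fubini's theorem, applied to the measurable set $E$, gives

$$|E|\ge(1-\eta')^2|\mathcal D'|.$$

The required smallness of $\epsilon$ does not depend on the sequence $\mu_i$. Hence

$$\limsup_{\mu\to0}|\mathcal D'\setminus\mathcal K_\mu|\le2\eta'|\mathcal D'|.$$

The region $\mathcal D(A,\epsilon)$ is fibred over the sphere of directions of the angular momentum by rotated copies of $\mathcal D'$. Its Liouville measure is $C$ times the product of spherical area and Liouville measure on the fibre, and $C$ is bounded above and below. Taking $\eta'$ small in terms of $\eta$ and $A$ proves the Theorem. ∎
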